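# The fast Newtonian limit of the Einstein–Euler equations on the torus with gravitational waves of order-one energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Newtonian limit of the Einstein–Euler equations on the three-torus for large ill-prepared data without symmetry. The data carry gravitational waves whose energy is comparable with the rest energy of the fluid. These waves do not disperse, and their frequencies depend on a background that they drive themselves. We prove existence on a time interval independent of the speed of light, and we show that the mean metric converges to a Bianchi I solution with dust and massless Vlasov matter. Under a non-resonance condition, which holds for almost every initial mean metric, the fluid converges to a solution of an Euler–Poisson system in which standing waves are an additional source of gravity. The convergence holds as long as that solution is regular. We also characterize the smooth limiting data, and we show that non-resonance is necessary for a unique fluid limit whenever the wave vectors span $\mathbb R^3$.

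## 1. Introduction

### 1.1. The model

Cosmological structure is usually computed with Newtonian gravity in a periodic box, whose expansion is prescribed by a homogeneous solution of the Einstein equations. The Newtonian limit problem asks when general relativity justifies this procedure. The averaging problem asks how the contents of the box act back on its expansion. We refer to [B+, GW1, O4] for background.

We consider both questions for a barotropic fluid on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. In the dimensionless variables of the Appendix, the Einstein–Euler equations are
$$
\mathrm{Ric}(\mathbf g)-\tfrac12R(\mathbf g)\mathbf g+\Lambda\mathbf g=\mu\,u\otimes u+\epsilon^2p\,\mathbf g,\qquad \mu=\rho+\epsilon^2p,\qquad \mathbf g(u,u)=-1. \tag{1.1}
$$
Here $\epsilon$ is the inverse of the speed of light, $\Lambda\in\mathbb R$ is fixed, $\rho>0$ is the density and $u$ is the four-velocity. The pressure law $p\in C^\infty(0,\infty)$ satisfies $p>0$ and $p'>0$. We write
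$$
\mathbf g=-N^2dt^2+\epsilon^2g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad u_i=\epsilon^2v_i. \tag{1.2}
$$
The second fundamental form of the slices is $\epsilon^2k$, with the sign for which $\tau=\operatorname{tr}_gk$ is the expansion. Let $\langle\cdot\rangle$ denote the coordinate mean over $\mathbb T^3$. We use the constant mean curvature, spatially harmonic gauge (cf. [AM]):
$$
\partial_i\tau=0,\qquad \Delta_gx^i=0,\qquad \langle N\rangle=1,\qquad\langle\beta\rangle=0. \tag{1.3}
$$
With $W=(1+\epsilon^2|v|_g^2)^{1/2}$ and $J=\mu Wv$, the constraint equations are
$$
\epsilon^{-2}R(g)+\tau^2-|k|_g^2=2(\rho+\Lambda)+2\epsilon^2\mu|v|_g^2,\qquad \nabla^jk_{ij}=-\epsilon^2J_i. \tag{1.4}
$$
An *initial data set* is a smooth quadruple $(g,k,\rho,v)$ with $\rho>0$ that satisfies (1.4) and the first two conditions in (1.3).

Finally, we separate the means from the fluctuations:
$$
g=\gamma+\epsilon h,\qquad k=\kappa+\tfrac12q,\qquad N=1+\epsilon^2\Phi,\qquad \gamma=\langle g\rangle,\qquad\kappa=\langle k\rangle . \tag{1.5}
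$$
We allow $h$ and $q$ to be of order one. They then oscillate in time with frequency of order $\epsilon^{-1}$, and their energy density $\frac18(|q|^2+|\partial h|^2)$ is comparable with $\rho$.

### 1.2. Previous results on the Newtonian and high-frequency limits

The Newtonian limit without symmetry was first proved by Rendall [R] for isolated Vlasov matter. Frittelli and Reula [FR] obtained estimates for initialized data, and Oliynyk [O1] treated isolated fluids. On the torus, Oliynyk [O2] proved convergence to the cosmological Euler–Poisson system, with expansions to every order, for suitably prepared data. Results on cosmological scales and for long times are in [O4, LO].

Ill-prepared data were considered by Oliynyk [O3] on $\mathbb R^3$, under the name *fast Newtonian limit*. There the waves have metric amplitude $O(\epsilon^2)$, one order less than in (1.5), and they disperse. In all these works the radiation is too weak to appear in the limit equations.

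The backreaction of stronger waves was derived formally by Isaacson [I] and Choquet-Bruhat [CB2]. Burnett [Bu] conjectured that high-frequency limits of vacuum spacetimes are the solutions of the Einstein–massless Vlasov system. Rigorous results in vacuum are due to Huneau and Luk [HL1], Luk and Rodnianski [LR], Touati [T] and others; see the survey [HL2].

In the presence of matter, Green and Wald [GW1] showed that the effective stress tensor is trace-free, assuming that a suitable family of solutions exists. The explicit families in [GW2, SW] and the Einstein–Euler theory in [LL] rely on symmetry. Periodic standing waves were simulated in vacuum in [IYN]. Waves are known to generate density fluctuations in formal second-order perturbation theory [NH]. Szybka and Naqvi [SN] found that test particles in a Gowdy spacetime are attracted to the antinodes of a standing wave, and they suggested that the effect is general.

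To our knowledge, the Newtonian limit with radiation of order-one energy has remained open without symmetry, both as to the existence of the solutions and as to their limit. The purpose of this paper is to settle this problem on the torus, in the scaling (1.5). We do not treat inhomogeneous macroscopic backgrounds.

### 1.3. Our results

Let $\|\cdot\|_m$ be the norm of $H^m(\mathbb T^3)$ and let $\|\cdot\|$ be the Euclidean norm of a matrix. Set
$$
X_m=1+\|h\|_{m+1}+\|(k,\rho,v)\|_m,\qquad \mathcal M_m=X_m+\|\gamma\|+\|\gamma^{-1}\|+\|1/\rho\|_{L^\infty}. \tag{1.6}
$$
We begin with uniform existence.

**Theorem 1.1.** *For every $M_0$ there are $\epsilon_0,T_0,M_1>0$ with the following property. If $0<\epsilon\le\epsilon_0$, every initial data set with $\mathcal M_4\le M_0$ generates a unique smooth solution of (1.1)–(1.3) on $[0,T_0]\times\mathbb T^3$, and on this interval*
$$
\mathcal M_4+\|\Phi\|_6+\epsilon^{-1}\|\beta\|_6\le M_1. \tag{1.7}
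$$

A family of initial data sets *converges* to $\mathcal U_0=(\gamma_0,\kappa_0,h_0,q_0,\rho_0,v_0)$ if $\mathcal M_4(0)$ is bounded and, as $\epsilon\to0$,
$$
d_\epsilon:=\|(\gamma^\epsilon,\kappa^\epsilon)(0)-(\gamma_0,\kappa_0)\|+\|h^\epsilon(0)-h_0\|_1+\|(q^\epsilon,\rho^\epsilon,v^\epsilon)(0)-(q_0,\rho_0,v_0)\|_0\to0. \tag{1.8}
$$

Unless stated otherwise, traces, contractions and $\Delta$ refer to the flat metric $\gamma$. For symmetric tensors we put
$$
S\cdot S'=\gamma^{ia}\gamma^{jb}S_{ij}S'_{ab},\qquad |S|^2=S\cdot\overline S,\qquad S\circ S'=S\gamma^{-1}S'+S'\gamma^{-1}S.
$$
A tensor field is *TT* if it has zero mean, trace and divergence. We call $\mathcal U_0$ *admissible* if $\gamma_0>0$, $\rho_0>0$, the fields $h_0,q_0$ are TT for $\gamma_0$, and
$$
(\operatorname{tr}\kappa_0)^2-|\kappa_0|^2=2(\langle\rho_0\rangle+\Lambda)+\tfrac14\langle|q_0|^2+|\partial h_0|^2\rangle,\qquad\langle q_0\cdot\partial_ih_0\rangle=0. \tag{1.9}
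$$

For $\xi\in\mathbb Z^3\setminus\{0\}$ let $\omega_\xi=(\gamma^{ij}\xi_i\xi_j)^{1/2}$. Let $P_\xi$ be the $\gamma$-orthogonal projection of complex symmetric tensors onto $\mathcal T_\xi=\{S:\operatorname{tr}S=0,\ \xi^iS_{ij}=0\}$. At $t=0$ define
$$
A_\xi=\tfrac12\big(\hat q_0(\xi)+i\omega_\xi\hat h_0(\xi)\big),\qquad n_\xi=\frac{\sqrt{\det\gamma}}{2\omega_\xi}|A_\xi|^2,\qquad \nu_\xi=\frac{\sqrt{\det\gamma}}{2\omega_\xi}A_\xi\cdot\overline{A_{-\xi}}. \tag{1.10}
$$
The *spectrum* of $\mathcal U_0$ is $\{\xi:n_\xi\ne0\}$. By Parseval's identity, the last term of the first equation in (1.9) equals $2(\det\gamma_0)^{-1/2}\sum n_\xi\omega_\xi$, and the second equation says that $\sum n_\xi\xi=0$.

The limit system has three parts. The background solves
$$
\begin{gathered}
\dot\gamma=2\kappa,\qquad\dot\kappa=\kappa\circ\kappa-(\operatorname{tr}\kappa)\kappa+\big(\tfrac12\varrho+\Lambda\big)\gamma+\Pi,\qquad\dot\varrho=-(\operatorname{tr}\kappa)\varrho,\\
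\Pi=\frac1{\sqrt{\det\gamma}}\sum_\xi n_\xi\frac{\xi\otimes\xi}{\omega_\xi},
\end{gathered} \tag{1.11}
$$
with data $(\gamma_0,\kappa_0,\langle\rho_0\rangle)$. These are the Bianchi I Einstein equations with dust and a massless Vlasov field $\sum n_\xi\delta_\xi$. The amplitudes solve
$$
\dot A_\xi=L_\xi A_\xi:=\dot P_\xi A_\xi+P_\xi(\kappa\circ A_\xi)+\tfrac12\Big(\frac{\dot\omega_\xi}{\omega_\xi}-\operatorname{tr}\kappa\Big)A_\xi. \tag{1.12}
$$
The fluid solves, with data $(\rho_0,v_0)$ and $\langle\Phi\rangle=0$,
$$
\left\{\begin{aligned}
&\partial_t\rho+\partial_i(\rho v^i)+(\operatorname{tr}\kappa)\rho=0,\\
&\partial_tv_i+v^j\partial_jv_i+\rho^{-1}\partial_ip(\rho)+\partial_i\Phi=0,\\
&\Delta\Phi=\tfrac12(\rho-\langle\rho\rangle)+D,\qquad D=\frac1{\sqrt{\det\gamma}}\sum_\xi\nu_\xi\,\omega_\xi\,e^{2i\xi\cdot x}.
\end{aligned}\right. \tag{1.13}
$$

The solutions of (1.11) and (1.12) are analytic in $t$ (Lemma 2.3). A pair $(\xi,\eta)$ is *resonant* if
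$$
\eta\ne\pm\xi,\qquad\omega_\xi(t)\equiv\omega_\eta(t),\qquad A_\xi(t)\cdot\overline{A_\eta(t)}\not\equiv0 .
$$
We call $\mathcal U_0$ *non-resonant* if it has no resonant pair. Frequencies are allowed to cross during the evolution.

**Theorem 1.2.** *Let a family of initial data sets converge to $\mathcal U_0$. Then $\mathcal U_0$ is admissible, and the solutions of Theorem 1.1 have the following properties.*

1. *The solution of (1.11)–(1.12) exists on $[0,T_0]$. Put $\theta_\xi^\epsilon(t)=\int_0^t\omega_\xi(\gamma^\epsilon)\,dt'$. For small $\epsilon$, uniformly on $[0,T_0]$,*
$$
\|(\gamma^\epsilon,\kappa^\epsilon,\langle\rho^\epsilon\rangle)-(\gamma,\kappa,\varrho)\|+\Big\|q^\epsilon-2\operatorname{Re}\sum_\xi A_\xi e^{i\xi\cdot x+i\theta^\epsilon_\xi/\epsilon}\Big\|_0\le C(\epsilon+d_\epsilon). \tag{1.14}
$$
2. *If $\mathcal U_0$ is non-resonant, then $(\rho^\epsilon,v^\epsilon)\to(\rho,v)$ in $C([0,T_0];H^s)$ for every $s<4$, and $\Phi^\epsilon\to\Phi$ weakly-$*$ in $L^\infty(0,T_0;H^6)$. The limit is the unique solution of (1.13).*
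3. *Suppose that $\mathcal U_0$ is non-resonant and that (1.11)–(1.13) has a solution on $[0,T]$ with $\gamma>0$, $\rho>0$ and $(\rho,v)\in C([0,T];H^3)$. Then for small $\epsilon$ the relativistic solutions exist on $[0,T]$ and obey a bound of the form (1.7), and parts 1 and 2 hold on $[0,T]$.*

**Remark 1.1.** If the six entries of $\gamma_0^{-1}$ are rationally independent, then $\omega_\xi(0)=\omega_\eta(0)$ forces $\eta=\pm\xi$. Hence for almost every $\gamma_0$ all admissible data are non-resonant.

**Remark 1.2.** System (1.13) is the usual Euler–Poisson system on the background $\gamma$ exactly when all $\nu_\xi$ vanish. Otherwise, standing waves act as a density fluctuation $2D$. For a uniform fluid at rest we get $\partial_t^2(\rho-\langle\rho\rangle)=\rho_0D$ at $t=0$, so the waves alone create structure of order one.

If $h_0=0$ and $q_0=\operatorname{diag}(0,1,-1)\cos x^1$ with $\gamma_0=I$, then $D$ is a positive multiple of $\cos2x^1$. Its potential wells lie at the antinodes, in agreement with [SN].

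**Remark 1.3.** In the coordinates $y=\epsilon x$, the solutions have period $2\pi\epsilon$ and converge uniformly to $-dt^2+\gamma_{ij}dy^idy^j$. The first derivatives of $g$ are bounded, while the curvature is in general of size $\epsilon^{-1}$. This is the regime of [Bu, GW1]. By (1.11), the only backreaction in this periodic setting is the Vlasov field of the waves. The inhomogeneities of the fluid contribute nothing.

The last theorem shows that no condition is missing from (1.9), and that non-resonance is needed.

**Theorem 1.3.** *Let $\mathcal U_0$ be smooth and admissible.*

1. *Some family of initial data sets converges to $\mathcal U_0$. If the spectrum spans $\mathbb R^3$, one can take $d_\epsilon=O(\epsilon)$.*
2. *Suppose that the spectrum spans $\mathbb R^3$ and that there is a resonant pair. For every sufficiently small $T>0$ there is a family converging to $\mathcal U_0$, with $d_\epsilon=O(\epsilon)$, for which $(\rho^\epsilon,v^\epsilon)$ has no limit in $\mathcal D'((0,T)\times\mathbb T^3)$.*

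**Remark 1.4.** Resonance occurs for the cubic wave pattern simulated in vacuum in [IYN]. Take
$$
\Lambda=0,\quad\gamma_0=I,\quad\kappa_0=\sqrt{11/24}\,I,\quad\rho_0=1,\quad v_0=0,\quad h_0=0,\quad q_0=\sum_{l=1}^3S_l\cos x^l,
$$
where $S_1=\operatorname{diag}(0,1,-1)$ and $S_2,S_3$ are its cyclic permutations. The background is isotropic and $S_1\cdot S_2=-1$, so the first two coordinate vectors form a resonant pair. For these data the expansion of the universe has a unique limit, but the motion of the matter does not.

We now comment on the proofs. In the gauge (1.3), and with the covariant velocity $v_i$ as unknown, the fluid equations contain no singular term. The singular part of the gravitational equations has coefficients with bounded gradients, so the energy method of Klainerman and Majda [KM] applies.

To pass to the limit we filter the oscillations as in Schochet [S]. Since the frequencies depend on the solution, we use its exact phases, following Métivier and Schochet [MS]. Three facts then close the argument.

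- Exact three-wave resonances are collinear, and a rotation symmetry makes their coefficients vanish. This is a form of the absence of self-interaction found in [CB2].
- Heron's formula bounds all other three-wave divisors from below, uniformly along the moving metric.
- The averaged background is analytic in time. Two frequencies therefore either coincide identically or cross at isolated times.

For a resonant pair, a change of size $\epsilon$ in the mean metric changes the relative phase by order one. This is the source of the divergence in Theorem 1.3.

**Notations.** We write $f^\perp=f-\langle f\rangle$ and $\hat f(\xi)=\langle fe^{-i\xi\cdot x}\rangle$. Wave vectors are always nonzero, and $|\xi|$ is the Euclidean length. The space $\ell^2_m$ has norm $(\sum|\xi|^{2m}\|A_\xi\|^2)^{1/2}$; note that $\ell^2_3\subset\ell^1$. The symbol $O_m(\epsilon)$ denotes a function bounded by $C\epsilon$ in $H^m$, uniformly in time. Constants never depend on $\epsilon$.

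Section 2 collects auxiliary results. Sections 3, 4 and 5 prove Theorems 1.1, 1.2 and 1.3, respectively. The Appendix derives the scaled equations.

## 2. Preliminaries

We first recall the Moser inequalities.

**Lemma 2.1** ([KM]). *For $m\ge1$ and $|\alpha|\le m$,*
$$
\begin{aligned}
\|fw\|_m&\le C_m(\|f\|_{L^\infty}\|w\|_m+\|w\|_{L^\infty}\|f\|_m),\\
\|[\partial^\alpha,f]w\|_0&\le C_m(\|\partial f\|_{L^\infty}\|w\|_{m-1}+\|\partial f\|_{m-1}\|w\|_{L^\infty}).
\end{aligned}
$$
*If $F$ is smooth and $w$ takes values in a fixed compact subset of its domain, then $\|\partial F(w)\|_{m-1}\le C_m\|w\|_m$.*

In the next lemma it matters that the smallness of $\epsilon$ does not depend on $m$.

**Lemma 2.2.** *Let $g=\gamma+\epsilon h$ with $\|\gamma\|+\|\gamma^{-1}\|+\|h\|_4\le M$, and let $\epsilon$ be small depending on $M$. Then $\varphi\mapsto(g^{ab}\partial_a\partial_b\varphi)^\perp$ is an isomorphism between the mean-zero subspaces of $H^4$ and $H^2$, with inverse bounded by $C(M)$. If $\varphi$ is smooth, has zero mean and satisfies $(g^{ab}\partial_a\partial_b\varphi-F)^\perp=0$, then*
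$$
\|\varphi\|_{m+2}\le C_m(M)\big(\|F\|_m+\|h\|_m\|F\|_2\big),\qquad m\ge2. \tag{2.1}
$$

*Proof.* The operator $g^{ab}\partial_a\partial_b-\Delta$ has norm $O(\epsilon)$ from $H^4$ to $H^2$ and from $H^2$ to $L^2$. This gives invertibility at both levels. Applying the $H^2$ estimate to $\partial^\alpha\varphi$ and using Lemma 2.1, we get
$$
\|\varphi\|_{m+2}\le C_m\big(\|F\|_m+\|\varphi\|_{m+1}+\|h\|_m\|\varphi\|_4\big).
$$
Interpolation removes the middle term. ∎

Next we record the structure of the Ricci tensor; see [L+]. Put $\Gamma_j=g_{jl}g^{ab}\Gamma^l_{ab}$, which vanishes in harmonic coordinates, and $C_{iac}=\frac12(\partial_ah_{ic}+\partial_ch_{ia}-\partial_ih_{ac})$. Then
$$
\begin{gathered}
R_{ij}(g)=-\tfrac\epsilon2g^{ab}\partial_a\partial_bh_{ij}+\nabla_{(i}\Gamma_{j)}+\epsilon^2Q_{ij}(g,\partial h),\\
Q_{ij}=g^{ab}g^{cd}(\partial_ah_{ci}\partial_bh_{dj}-C_{iac}C_{jbd}).
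\end{gathered} \tag{2.2}
$$
If $h$ is TT, the means of $\partial_ah_{ic}\partial^ch^a_j$ and $\partial_ah_{ic}\partial_jh^{ac}$ vanish after integration by parts. Hence
$$
\langle h^{ab}\partial_a\partial_bh\rangle=0,\qquad\langle Q_{ij}(\gamma,\partial h)\rangle=\tfrac14\langle(\partial_ah\circ\partial^ah)_{ij}\rangle-\tfrac14\langle\partial_ih\cdot\partial_jh\rangle. \tag{2.3}
$$
Suppose that $h$ is bounded in $H^4$, that it is TT up to $O_2(\epsilon)$, and that $\Gamma_j=O_1(\epsilon^2)$. Contracting (2.2) with $g^{ij}$ then gives
$$
\epsilon^{-2}\langle R(g)\rangle=\tfrac12\langle h\cdot\Delta h\rangle+\langle\operatorname{tr}Q\rangle+O(\epsilon)=-\tfrac14\langle|\partial h|^2\rangle+O(\epsilon). \tag{2.4}
$$

The projection $P_\xi$ is analytic in $\gamma$, and it is even and homogeneous of degree zero in $\xi$. Using $\dot\gamma=2\kappa$, we regard $L_\xi$ as a function of $(\gamma,\kappa)$. This function and its derivatives are locally bounded, uniformly in $\xi$.

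**Lemma 2.3.** *Let $\dot\gamma=2\kappa$. A solution of (1.12) that starts in $\mathcal T_\xi$ remains there, and the expressions for $n_\xi$ and $\nu_\xi$ in (1.10) are constant in time. The solutions of (1.11)–(1.12) are real analytic in $t$.*

*Proof.* Differentiating $P^2=P$ gives $P\dot P=\dot P(I-P)$. Therefore $Y=(I-P)A$ solves
$$
\dot Y=-\dot PY+\tfrac12(\dot\omega/\omega-\operatorname{tr}\kappa)Y,
$$
and $Y=0$. Let $A,A'$ be two solutions in $\mathcal T_\xi$. Then $(\dot PA)\cdot\overline{A'}=0$. Differentiating the metric in $A\cdot\overline{A'}$ produces $-2(\kappa\circ A)\cdot\overline{A'}$, which cancels the corresponding terms of (1.12). Thus
$$
\tfrac d{dt}(A\cdot\overline{A'})=(\dot\omega/\omega-\operatorname{tr}\kappa)\,A\cdot\overline{A'}.
$$
Since $L_{-\xi}=L_\xi$ and $\frac d{dt}\log\sqrt{\det\gamma}=\operatorname{tr}\kappa$, both conservation laws follow.

On the set $\operatorname{Re}\gamma^{-1}>0$, each $\omega_\xi$ is holomorphic, and $|\omega_\xi|\ge c|\xi|$ locally uniformly. As $\sum n_\xi|\xi|<\infty$, the function $\Pi$ is analytic in $\gamma$. So (1.11) is an analytic ordinary differential equation, and (1.12) is linear with analytic coefficients. ∎

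The following estimate controls the small divisors.

**Lemma 2.4.** *Let $\|\gamma\|+\|\gamma^{-1}\|+\|\dot\gamma\|\le M$. Let $\eta,\zeta\in\mathbb Z^3$ be linearly independent, $\xi=\eta+\zeta$ and $\Omega=\pm\omega_\eta\pm\omega_\zeta-\omega_\xi$. Then*
$$
|\Omega|^{-1}\le C(M)|\xi||\eta||\zeta|,\qquad|\dot\Omega|\le C(M)|\Omega|.
$$

*Proof.* At a given time, order the three frequencies as $l_1\ge l_2\ge l_3$. They are the sides of a triangle, and $|\Omega|$ is one of $f_0=l_1+l_2+l_3$ and $f_j=f_0-2l_j$. With $w=\eta\times\zeta\in\mathbb Z^3\setminus\{0\}$, Heron's formula gives
$$
f_0f_1f_2f_3=4\gamma_{ij}w^iw^j/\det\gamma .
$$
The right side is bounded below and has bounded logarithmic derivative. The triangle inequality gives
$$
l_1\le f_0\le3l_1,\qquad l_3\le f_2\le2l_3,\qquad l_2\le f_3\le2l_2.
$$
Hence $f_1\ge c/(l_1l_2l_3)$, and the first estimate follows.

We have $|\dot l_j|\le Cl_j$. We also have $|\dot l_1-\dot l_2|\le Cl_3$, because $\xi\mapsto\dot\omega_\xi$ is even and Lipschitz on $\mathbb R^3$. So $f_0,f_2,f_3$ have bounded logarithmic derivatives. By the product formula, so does $f_1$. ∎

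**Lemma 2.5.** *Let $\chi_j$ be real Lipschitz functions on $[0,T]$ with $\dot\chi_j=\lambda_j\psi_j+r_j$ and $\lambda_j\to\infty$. Suppose that $r_j$ is bounded in $L^\infty$, that $\psi_j$ is bounded in $W^{1,\infty}$, and that $\psi_j\to\psi$ uniformly, with $\psi\ne0$ almost everywhere. Then $e^{i\chi_j}\to0$ weakly-$*$ in $L^\infty(0,T)$.*

*Proof.* Smooth functions with compact support in $(0,T)\cap\{\psi\ne0\}$ are dense in $L^1$. On such a support, write $e^{i\chi_j}=(i\lambda_j\psi_j)^{-1}(\partial_t-ir_j)e^{i\chi_j}$ and integrate by parts. ∎

Finally, we quote the classical local theory for fixed $\epsilon$.

**Theorem 2.1** ([CB1], [CB3, Chapter IX]). *Smooth data on $\mathbb T^3$ that satisfy the Einstein–Euler constraints, with $\rho>0$ and $0<\epsilon^2p'(\rho)<1$, are induced on a Cauchy hypersurface of a smooth solution of (1.1). On either side of this hypersurface, the solution is unique near it up to isometry.*

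## 3. Uniform estimates

In this section indices are moved with $g$. By the Appendix, a solution of (1.1)–(1.3) satisfies
$$
(\partial_t-\mathcal L_\beta)g=2Nk, \tag{3.1}
$$
$$
(\partial_t-\mathcal L_\beta)k=\frac N{2\epsilon}g^{ab}\partial_a\partial_bh-NQ(g,\partial h)+\nabla^2\Phi+N(2kg^{-1}k-\tau k+\Sigma), \tag{3.2}
$$
$$
g^{ab}\partial_a\partial_b\Phi=\dot\tau+Nf, \tag{3.3}
$$
$$
g^{ab}\partial_a\partial_b\beta^i=2N\Gamma^i_{ab}k^{ab}+\epsilon^2\big[2NJ^i+(\tau g^{ij}-2k^{ij})\partial_j\Phi\big], \tag{3.4}
$$
where
$$
\Sigma=\big(\tfrac12(\rho-\epsilon^2p)+\Lambda\big)g+\epsilon^2\mu\,v\otimes v,\qquad f=|k|_g^2+\tfrac12(\rho+3\epsilon^2p)+\epsilon^2\mu|v|_g^2-\Lambda.
$$

Regard $\mathbf n=N^{-1}(\partial_t-\beta^a\partial_a)$ and $u=W\mathbf n+v^a\partial_a$ as differential operators, and put
$$
\mathcal D^i=g^{ij}\partial_j+\epsilon^2W^{-1}v^i\mathbf n,\qquad G^{ij}=g^{ij}-\epsilon^2W^{-2}v^iv^j.
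$$
The fluid equations take the symmetric form
$$
\frac{p'}\mu u(\rho)+p'\mathcal D^iv_i=p'F_0,\qquad\mu G^{ij}u(v_j)+p'\mathcal D^i\rho=\mu G^{ij}F_j, \tag{3.5}
$$
with
$$
\begin{aligned}
F_0&=-W\tau-\epsilon^2N^{-1}v^a\partial_a\Phi+\epsilon^2W^{-1}\big(k_{ab}v^av^b+N^{-1}v^av_b\partial_a\beta^b\big),\\
F_j&=-W^2N^{-1}\partial_j\Phi+\tfrac\epsilon2v^av^b\partial_jh_{ab}+WN^{-1}v_a\partial_j\beta^a .
\end{aligned}
$$

Theorem 1.1 rests on the following a priori estimate, which is linear in the highest norm.

**Proposition 3.1.** *Let a smooth solution satisfy $\mathcal M_3\le M$ on $[0,T)$, with $\epsilon$ small depending only on $M$. Then, for every $m\ge3$,*
$$
X_m(t)\le K_me^{C_mt}X_m(0),\qquad\|\dot\gamma\|+\|\partial_t(\rho,v)\|_{m-1}\le C_mX_m .
$$
*Here $C_m$ depends on $m$ and $M$. The constant $K_m\geq 1$ depends only on $m$ and on an upper bound for $\|\gamma\|,\|\gamma^{-1}\|,\rho,1/\rho$ on $[0,T)$.*

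We first estimate the lapse and the shift.

**Lemma 3.1.** *Under these hypotheses, $\|\Phi\|_{m+2}+\epsilon^{-1}\|\beta\|_{m+2}\le C_mX_m$ for $m\ge3$.*

*Proof.* Lemma 2.1 gives $\|f\|_m\le C_mX_m$. Since $\dot\tau$ is constant in space, Lemma 2.2 applied to (3.3) gives $\|\Phi\|_4\le C(1+\epsilon^2\|\Phi\|_2)$. Hence $\|\Phi\|_4\le C$. Now (2.1) gives $\|\Phi\|_{m+2}\le C_m(X_m+\|\Phi\|_m)$, and interpolation removes the last term.

Since $\Gamma^i_{ab}=\epsilon g^{ij}C_{jab}$, the right side of (3.4) is bounded by $C_m\epsilon X_m$ in $H^m$, and in particular by $C\epsilon$ in $H^3$. Another application of (2.1) finishes the proof. ∎

*Proof of Proposition 3.1.* Put $z_b=\partial_bh$. Equation (3.2) and the spatial derivative of (3.1) read
$$
(\partial_t-\beta^a\partial_a)k-\frac N{2\epsilon}g^{ab}\partial_az_b=\mathcal G_0,\qquad(\partial_t-\beta^a\partial_a)z_b-\frac{2N}\epsilon\partial_bk=\mathcal G_b .
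$$
Here $\mathcal G_0$ collects the other terms of (3.2), and
$$
(\mathcal G_b)_{ij}=2\epsilon k_{ij}\partial_b\Phi+\partial_b\beta^a\,\partial_ah_{ij}+\epsilon^{-1}\partial_b\big(g_{aj}\partial_i\beta^a+g_{ia}\partial_j\beta^a\big).
$$
This system is symmetrized by $\operatorname{diag}(4,g^{ab})$.

Multiply (3.5) by $N$. The matrix in front of $\partial_t$ then depends only on $(\epsilon,g,\rho,v)$, and it equals $\operatorname{diag}(p'/\rho,\rho\gamma^{-1})+O(\epsilon)$. Altogether, $U=(k,z,\rho,v)$ solves
$$
\partial_tU+\mathcal K^a\partial_aU=\mathcal G,
$$
with a positive block diagonal matrix $\mathcal S$ such that each $\mathcal S\mathcal K^a$ is symmetric.

The fluid block is regular in $\epsilon$. Together with (3.1), this gives the stated bounds on time derivatives, and also $\|\partial_t\mathcal S\|_{L^\infty}\le C$.

The only unbounded entries of $\mathcal K^a$ and $\mathcal S\mathcal K^a$ are constant multiples of $N/\epsilon$ and $Ng^{ab}/\epsilon$. Their spatial derivatives are bounded, by (1.5). Lemmas 2.1 and 3.1 therefore give
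$$
\|\partial\mathcal K\|_{L^\infty}+\|\partial(\mathcal S\mathcal K)\|_{L^\infty}\le C,\qquad\|\partial\mathcal K\|_{m-1}+\|\mathcal G\|_m\le C_mX_m .
$$
Let $\mathcal E_m=1+\sum_{|\alpha|\le m}\int(\partial^\alpha U)^{\mathsf T}\mathcal S\,\partial^\alpha U\,dx$. Integration by parts and the commutator estimate yield
$$
\dot{\mathcal E}_m\le C_m\|U\|_m\big(\|U\|_m+\|\partial\mathcal K\|_{m-1}\|\partial U\|_{L^\infty}+\|\mathcal G\|_m\big)\le C_m\mathcal E_m .
$$
For small $\epsilon$, the matrix $\mathcal S$ is within a factor two of its value at $\epsilon=0$. Since $\langle h\rangle=0$, the energy $\mathcal E_m$ is equivalent to $X_m^2$, with constants of the kind allowed for $K_m$. Gronwall's inequality completes the proof. ∎

Next we construct the gauge.

**Lemma 3.2.** *Let $\epsilon$ be small depending on $M$. An initial data set with $\mathcal M_3\le M$ generates a unique local smooth solution of (1.1)–(1.3). A solution with $\mathcal M_3\le M$ on a bounded interval $[0,T)$ extends beyond $T$.*

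*Proof.* Take the development of Theorem 2.1, with Gaussian coordinates about the initial slice. Let $H(\varphi)$ be the mean curvature of the graph of $\varphi$. The derivative of $H^\perp:H^4\to H^2$ at zero is
$$
\varphi\mapsto(\epsilon^{-2}\Delta_g\varphi-f\varphi)^\perp .
$$
By Lemma 2.2 it is invertible on mean-zero functions for small $\epsilon$. The implicit function theorem gives a locally unique family of constant mean curvature graphs $\varphi_r$ with $\langle\varphi_r\rangle=r$. They are smooth by elliptic regularity.

The function $\partial_r\varphi_r|_{r=0}$ has mean one and is annihilated by the linearized operator. As in Lemma 3.1, it equals $1+O(\epsilon^2)$. Hence the graphs form a foliation near the initial slice.

On each leaf solve $\Delta_g(x^i+\psi^i)=0$ with $\psi^i$ periodic. The solution is unique up to constants, and it can be chosen smooth in $r$ and zero at $r=0$. Thus $x+\psi$ gives harmonic coordinates for small $r$. What remains free is a reparametrization of time and a time-dependent translation. The conditions $\langle N\rangle=1$ and $\langle\beta\rangle=0$ fix both. This proves existence and uniqueness.

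If $\mathcal M_3\le M$ on $[0,T)$, Proposition 3.1 bounds all spatial Sobolev norms. For fixed $\epsilon$ the equations then bound the time derivatives. So the solution tends to a smooth initial data set at $T$, from which we restart.

The joined solution is continuous in time with values in $C^\infty$. Equations (3.3) and (3.4) determine $\Phi$ and $\beta$ smoothly from $(g,k,\rho,v)$. The evolution equations then show inductively that the solution is smooth across $T$. ∎

*Proof of Theorem 1.1.* Choose $K=K(M_0)$ such that initially $\|\gamma\|,\|\gamma^{-1}\|,\rho,1/\rho\le K/2$. Let $K_3$ correspond to the bound $K$, and put $M=3K+2K_3M_0+1$.

By Proposition 3.1 there is $T_0=T_0(M)>0$ with the following property. As long as $\mathcal M_3\le M$ and $t\le T_0$, those four quantities stay below $K$, and $X_3\le2K_3M_0$. Hence $\mathcal M_3\le M-1$. By continuity and Lemma 3.2, the solution exists on $[0,T_0]$. Proposition 3.1 and Lemma 3.1 with $m=4$ give (1.7). ∎

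## 4. Convergence to the averaged system

In this section we consider solutions that satisfy (1.7) on some interval $[0,T]$. Constants depend only on $M_1$ and $T$. We omit the superscript $\epsilon$ until we compare with the limit, and contractions again refer to $\gamma$.

We first extract the information contained in the constraints. Let $h^{TT}$ and $q^{TT}$ be obtained by applying $P_\xi$ to the Fourier coefficients of $h$ and $q$.

**Lemma 4.1.** *We have*
$$
h=h^{TT}+O_5(\epsilon),\qquad q=q^{TT}+O_4(\epsilon),\qquad\tau=\operatorname{tr}\kappa+O(\epsilon). \tag{4.1}
$$
*Moreover, at each time $(\gamma,\kappa,h,q,\rho)$ satisfies (1.9) up to $O(\epsilon)$.*

*Proof.* The Hamiltonian constraint and (2.2) give $\Delta\operatorname{tr}h=O_3(\epsilon)$, so $\operatorname{tr}h=O_5(\epsilon)$. The harmonic condition $g^{ab}C_{iab}=0$ then gives $\partial^ah_{ia}=O_4(\epsilon)$.

Since $\operatorname{tr}_gk=\tau$ is constant in space, we have $\tau=\operatorname{tr}\kappa+O(\epsilon)$ and $\operatorname{tr}q=O_4(\epsilon)$. The momentum constraint gives $\partial^aq_{ia}=O_3(\epsilon)$. Now (4.1) follows from
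$$
\|(I-P_\xi)S\|\le C\big(|\operatorname{tr}S|+|\xi|^{-1}\|\xi^iS_{ij}\|\big).
$$

The mean of the Hamiltonian constraint, together with (2.4), gives the first relation in (1.9). For the second, take the mean of
$$
\sqrt{\det g}\,\nabla^jk_{ij}=\partial_j\big(\sqrt{\det g}\,g^{ja}k_{ia}\big)-\tfrac12\sqrt{\det g}\,g^{ac}g^{bd}k_{cd}\,\partial_ig_{ab}. \tag{4.2}
$$
The left side is $O(\epsilon^2)$. The mean of the right side is $-\frac\epsilon4\sqrt{\det\gamma}\,\langle q\cdot\partial_ih\rangle+O(\epsilon^2)$. ∎

By (1.7) and (4.1), equations (3.1) and (3.2) become
$$
\dot\gamma=2\kappa+O(\epsilon^2),\qquad\partial_th=\epsilon^{-1}q+\epsilon^{-1}\mathcal L_\beta\gamma+O_4(\epsilon), \tag{4.3}
$$
$$
\begin{aligned}
\partial_tk={}&\frac1{2\epsilon}\Delta h+\kappa\circ\kappa+\kappa\circ q-(\operatorname{tr}\kappa)\big(\kappa+\tfrac12q\big)\\
&+\partial^2\Phi+\big(\tfrac12\rho+\Lambda\big)\gamma+\mathcal N(h^{TT},q^{TT})+O_3(\epsilon),
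\end{aligned} \tag{4.4}
$$
where
$$
\mathcal N(h,q)=\tfrac14q\circ q-\tfrac12h^{ab}\partial_a\partial_bh-Q(\gamma,\partial h).
$$
Likewise, (3.5) shows that the first two equations of (1.13) hold up to $O_3(\epsilon)$. Equation (3.3) gives
$$
\Delta\Phi=\big(\tfrac12\rho+\kappa\cdot q+\tfrac14|q|^2\big)^\perp+O_3(\epsilon). \tag{4.5}
$$

Define the filtered amplitudes
$$
A_\xi=\tfrac12e^{-i\theta_\xi/\epsilon}P_\xi\big(\hat q(\xi)+i\omega_\xi\hat h(\xi)\big),\qquad A^+_\xi=A_\xi,\qquad A^-_\xi=\overline{A_{-\xi}} .
$$
They are bounded in $\ell^2_4$, and
$$
P_\xi\hat q=e^{i\theta_\xi/\epsilon}A^+_\xi+e^{-i\theta_\xi/\epsilon}A^-_\xi,\qquad i\omega_\xi P_\xi\hat h=e^{i\theta_\xi/\epsilon}A^+_\xi-e^{-i\theta_\xi/\epsilon}A^-_\xi. \tag{4.6}
$$

We regard $Z=(\gamma,\kappa,\langle\rho\rangle,A)$ as an element of $\mathcal X=\mathbb R^{13}\times\ell^2_0$. Let $\mathcal F$ be the vector field on $\mathcal X$ given by (1.11)–(1.12), with $\Pi$ written as
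$$
\Pi=\frac12\sum_\xi|A_\xi|^2\,\frac{\xi\otimes\xi}{\omega_\xi^2}. \tag{4.7}
$$
By Lemma 2.3, this form gives the same solutions for admissible data. The field $\mathcal F$ is Lipschitz on sets where $Z$ and $\gamma^{-1}$ are bounded. The main step is the following averaging estimate.

**Lemma 4.2.** *Uniformly on $[0,T]$, we have $Z(t)=Z(0)+\int_0^t\mathcal F(Z)\,dt'+O(\epsilon)$ in $\mathcal X$.*

*Proof.* For $\gamma$ this is (4.3). For $\langle\rho\rangle$ it is the mean of the continuity equation. Note also that $\dot\kappa$ is bounded, by the mean of (4.4).

*The amplitudes.* The projection $P_\xi$ annihilates the Fourier coefficients of $\mathcal L_\beta\gamma$, $\partial^2\Phi$ and $\rho\gamma$. Differentiate $A_\xi$ and use (4.1), (4.3), (4.4) and (4.6). The terms of order $\epsilon^{-1}$ cancel, and we obtain
$$
\dot A_\xi=L_\xi A_\xi+e^{-2i\theta_\xi/\epsilon}L'_\xi A^-_\xi+\sum_{\eta+\zeta=\xi}\ \sum_{\sigma,\sigma'=\pm}e^{i\Theta/\epsilon}\,\mathcal B^{\sigma\sigma'}_{\eta\zeta}(A^\sigma_\eta,A^{\sigma'}_\zeta)+E_\xi. \tag{4.8}
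$$
Here $\|E\|_{\ell^2_3}\le C\epsilon$, $\Theta=\sigma\theta_\eta+\sigma'\theta_\zeta-\theta_\xi$, and
$$
L'_\xi S=P_\xi(\kappa\circ S)-\tfrac12(\dot\omega_\xi/\omega_\xi+\operatorname{tr}\kappa)S.
$$
In $L_\xi$ and $L'_\xi$ we have replaced $\dot\gamma$ by $2\kappa$ and put the difference into $E$.

The double sum in (4.8) is $e^{-i\theta_\xi/\epsilon}P_\xi\widehat{\mathcal N}(\xi)$. Since $\mathcal N$ is bounded in $H^3$, we get $\|\dot A\|_{\ell^2_3}\le C$. The form of $\mathcal N$ shows that the bilinear maps satisfy
$$
\|\mathcal B\|+\|\partial_t\mathcal B\|\le C\big(|\eta|/|\zeta|+|\zeta|/|\eta|\big).
$$

Suppose first that $\eta$ and $\zeta$ are collinear, so that $\mathcal T_\eta=\mathcal T_\zeta=\mathcal T_\xi$. Let $O$ be the $\gamma$-rotation through $\pi/2$ about their common axis. It fixes $\eta$ and $\zeta$ and commutes with $P_\xi$. Since $\mathcal N$ is formed by contractions with $\gamma$, we have
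$$
\mathcal B(OS,OS')=O\mathcal B(S,S').
$$
But $O$ acts as $-I$ on $\mathcal T_\xi$, the space of trace-free symmetric tensors on the orthogonal plane. Hence $\mathcal B(S,S')=-\mathcal B(S,S')$ for $S,S'\in\mathcal T_\xi$, and all collinear terms vanish.

For the other terms put $\Omega=\dot\Theta$. Lemma 2.4 gives
$$
\|\mathcal B/\Omega\|+\|\partial_t(\mathcal B/\Omega)\|\le C(|\eta|^3+|\zeta|^3).
$$
Write $e^{i\Theta/\epsilon}=\epsilon(i\Omega)^{-1}\partial_te^{i\Theta/\epsilon}$ and integrate by parts. By Young's convolution inequality and $\ell^2_3\subset\ell^1$, the time integral of the double sum is bounded in $\ell^2_0$ by
$$
C\epsilon\sup_{[0,T]}\|A\|_{\ell^2_3}\big(\|A\|_{\ell^2_3}+\|\dot A\|_{\ell^2_3}\big)\le C\epsilon .
$$
The term with $L'_\xi$ is treated in the same way, with divisor $2\omega_\xi\ge c$.

*The mean of $k$.* By (2.3), (4.6) and Parseval's identity,
$$
\langle\mathcal N\rangle=\Pi+\operatorname{Re}\sum_\xi e^{2i\theta_\xi/\epsilon}\Big(A_\xi\circ A_{-\xi}-\frac{A_\xi\cdot A_{-\xi}}{2\omega_\xi^2}\,\xi\otimes\xi\Big),
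$$
with $\Pi$ as in (4.7). Integration by parts shows that the time integral of the last sum is $O(\epsilon)$. The mean of (4.4) now gives the assertion for $\kappa$. ∎

We restore the superscript $\epsilon$, and let $Z$ solve $\dot Z=\mathcal F(Z)$. If $\epsilon+\|Z^\epsilon(0)-Z(0)\|_{\mathcal X}$ is small, Gronwall's inequality and continuation show that $Z$ exists on $[0,T]$ and that
$$
\sup_{[0,T]}\|Z^\epsilon-Z\|_{\mathcal X}\le C\big(\epsilon+\|Z^\epsilon(0)-Z(0)\|_{\mathcal X}\big). \tag{4.9}
$$
If the data converge to $\mathcal U_0$, then $\mathcal U_0$ is admissible by Lemma 4.1, and the initial distance in (4.9) is at most $Cd_\epsilon$. Together with (4.1) and (4.6), this proves (1.14) on $[0,T]$.

We turn to the fluid. The next lemma does not assume non-resonance.

**Lemma 4.3.** *Let the data converge to $\mathcal U_0$, and put $\chi^\epsilon_{\xi\eta}=(\theta^\epsilon_\xi-\theta^\epsilon_\eta)/\epsilon$. Every sequence $\epsilon\to0$ has a subsequence along which $(\rho^\epsilon,v^\epsilon,\Phi^\epsilon)$ converges in the topologies of Theorem 1.2 and each $e^{i\chi^\epsilon_{\xi\eta}}$ has a weak-$*$ limit $z_{\xi\eta}$. The limit solves (1.13) with $D$ replaced by $D+D_{\rm res}$, where*
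$$
D_{\rm res}=\frac12\sum_{(\xi,\eta)\ {\rm resonant}}z_{\xi\eta}(t)\,A_\xi\cdot\overline{A_\eta}\;e^{i(\xi-\eta)\cdot x}. \tag{4.10}
$$

*Proof.* The pair $(\rho^\epsilon,v^\epsilon)$ is bounded in $H^4$, and its time derivative is bounded in $H^3$. The Arzelà–Ascoli theorem, weak-$*$ compactness and a diagonal argument give the subsequence. The first two equations of (1.13) pass to the limit.

It remains to pass to the limit in (4.5). By (1.14), $q^\epsilon=w^\epsilon+\overline{w^\epsilon}+o(1)$ in $C([0,T];L^2)$, where
$$
w^\epsilon=\sum_\xi A_\xi e^{i\xi\cdot x+i\theta^\epsilon_\xi/\epsilon}.
$$
Since $|A_\xi(t)|\le C|A_\xi(0)|$ is summable, we may argue term by term. The phases in $w^\epsilon$ and $w^\epsilon\cdot w^\epsilon$ have positive derivatives, so both tend weakly to zero by Lemma 2.5. What remains of $\kappa^\epsilon\cdot q^\epsilon+\frac14|q^\epsilon|^2$ is
$$
\frac12w^\epsilon\cdot\overline{w^\epsilon}=\frac12\sum_{\xi,\eta}e^{i\chi^\epsilon_{\xi\eta}}A_\xi\cdot\overline{A_\eta}\,e^{i(\xi-\eta)\cdot x}.
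$$
If $\omega_\xi\not\equiv\omega_\eta$, their difference has finitely many zeros by analyticity, and Lemma 2.5 removes the term. The terms with $\eta=\xi$ are constant in space. The terms with $\eta=-\xi$ have $\chi^\epsilon_{\xi\eta}=0$, and they sum to $D$ by Lemma 2.3. The other nonzero terms give (4.10). ∎

*Proof of Theorem 1.2.* Admissibility and part 1 were proved above.

In the non-resonant case $D_{\rm res}=0$. Solutions of (1.13) in $C([0,T];H^3)$ with positive density are unique. This follows from the $L^2$ energy estimate with symmetrizer $\operatorname{diag}(p'/\rho,\rho\gamma^{-1})$ and the bound $\|\partial(\Phi_1-\Phi_2)\|_0\le C\|\rho_1-\rho_2\|_0$. So the whole family converges, which is part 2.

For part 3, suppose that a sequence of solutions obeys some bound of the form (1.7) on an interval $[0,T']\subset[0,T]$. By what we have proved and by interpolation, uniformly on $[0,T']$,
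$$
(\gamma^\epsilon,\kappa^\epsilon)\to(\gamma,\kappa),\qquad A^\epsilon\to A\ \text{ in }\ell^2_3,\qquad(\rho^\epsilon,v^\epsilon)\to(\rho,v)\ \text{ in }H^3 .
$$
By (4.1) and (4.6), it follows that
$$
\limsup_{\epsilon\to0}\ \sup_{[0,T']}\mathcal M_3\le M_*, \tag{4.11}
$$
where $M_*$ depends only on the limit solution on $[0,T]$.

Let $T^\epsilon\le T$ be the supremum of the times up to which the solution exists with $\mathcal M_3\le M_*+1$. Proposition 3.1 bounds $\mathcal M_4$ on $[0,T^\epsilon)$, uniformly in $\epsilon$. By Theorem 1.1, the solution extends with uniform bounds to $[0,T^\epsilon+2\delta]$ for some fixed $\delta>0$.

If $T^\epsilon<T$ along a sequence, then $\mathcal M_3(T^\epsilon)=M_*+1$. Pass to a subsequence with $T^\epsilon\to T_*$ and take $T'=\min(T,T_*+\delta)$. This contradicts (4.11). Hence $T^\epsilon=T$ for small $\epsilon$, and part 3 follows. ∎

## 5. Proof of Theorem 1.3

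We solve the constraints by the implicit function theorem in $\epsilon$, an approach that goes back to Lottermoser [Lo]. Conditions (1.9) play the role of the second-order obstructions on a flat torus found by Brill and Deser [BD].

**Lemma 5.1.** *Let $\mathcal U_0^\delta$ be a curve of smooth admissible data, continuous in every Sobolev norm, whose spectrum at $\delta=0$ spans $\mathbb R^3$. For small $\epsilon$ and $|\delta|$ there is an initial data set whose variables $(\gamma,\kappa,h,q,\rho,v)$ differ from $\mathcal U_0^\delta$ by at most $C\epsilon$. Here $h$ is measured in $H^5$ and $(q,\rho,v)$ in $H^4$, and $C$ is independent of $\delta$.*

*Proof.* We suppress $\delta$. The unknowns are a function $\phi\in H^7$ and a vector field $Y\in H^7$, both of mean zero, and constants $r\in\mathbb R$ and $\lambda\in\mathbb R^3$. Set
$$
\begin{gathered}
g=(1+\epsilon^2\phi)\gamma_0+\epsilon h_0-\epsilon^2\lambda^j\partial_jq_0,\qquad
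\tilde k=\kappa_0+\tfrac12q_0+\tfrac\epsilon2\lambda^j\partial_jh_0+\epsilon\mathcal L_Y\gamma_0,\\
k=\tilde k+\tfrac13(\operatorname{tr}_{\gamma_0}\kappa_0-\operatorname{tr}_g\tilde k)g,\qquad\rho=\rho_0+r,\qquad v=v_0 .
\end{gathered}
$$
Then $\operatorname{tr}_gk$ is constant. Let $\mathcal H$ be the left side minus the right side of the Hamiltonian constraint, and let $\mathcal C_i=\sqrt{\det g/\det\gamma_0}\,(\nabla^jk_{ij}+\epsilon^2J_i)$.

Since $h_0$ and $q_0$ are TT, we have $R(g)=O(\epsilon^2)$ and $\mathcal C=O(\epsilon)$. By (4.2) and (1.9), $\langle\mathcal C\rangle=O(\epsilon^2)$. Taylor's formula therefore shows that
$$
\Psi=\big(\epsilon^{-1}\mathcal C^\perp,\ \mathcal H,\ \epsilon^{-2}\langle\mathcal C\rangle\big)
$$
extends smoothly to $\epsilon=0$, with its first two components in $H^5$. At $\epsilon=0$,
$$
\begin{aligned}
\Psi_1&=\Delta Y+\tfrac13\nabla\operatorname{div}Y+\Psi_1^0,\\
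\Psi_2&=-2\Delta\phi-2r+\Psi_2^0,\\
(\Psi_3)_i&=-\tfrac14\langle\partial_ih_0\cdot\partial_jh_0+\partial_iq_0\cdot\partial_jq_0\rangle\lambda^j+\Psi_{3,i}^0(\phi,Y,r).
\end{aligned}
$$
The terms $\Psi_1^0$ and $\Psi_2^0$ depend only on the datum. By (2.4) and (1.9), $\langle\Psi_2^0\rangle=0$. The matrix multiplying $\lambda$ is invertible because the spectrum spans $\mathbb R^3$.

This triangular system has a solution with $r=0$, at which its derivative is invertible. The implicit function theorem, with parameters $\epsilon$ and $\delta$, gives bounded solutions of $\Psi=0$ with $r=O(\epsilon)$, uniformly in $\delta$. For fixed small $\epsilon>0$, the constraints form a second-order elliptic system for $(\phi,Y)$ with smooth coefficients. So these solutions are smooth.

It remains to pass to harmonic coordinates. As $h_0$ is TT, we have $\Delta_gx^i=O_6(\epsilon^2)$. The mean-zero solution of $\Delta_g(x^i+\psi^i)=0$ is therefore $O_7(\epsilon^2)$. This change of coordinates alters $g$ by $O_5(\epsilon^2)$ and $(k,\rho,v)$ by $O_4(\epsilon^2)$, which proves the lemma. ∎

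*Proof of Theorem 1.3, part 1.* If the spectrum spans $\mathbb R^3$, apply Lemma 5.1 to the constant curve.

Otherwise the spectrum lies in a plane. Choose three independent wave vectors $\xi_l$ outside this plane and nonzero real tensors $S_l\in\mathcal T_{\xi_l}$. Add $\delta\sum_lS_l\cos(\xi_l\cdot x)$ to $q_0$. This preserves the second condition in (1.9). The first is restored by subtracting a constant of size $O(\delta^2)$ from $\rho_0$. Apply the spanning case for each fixed small $\delta\ne0$, and let $\delta=\delta(\epsilon)$ tend to zero sufficiently slowly. ∎

*Proof of Theorem 1.3, part 2.* Fix a resonant pair $(\xi_0,\eta_0)$ and put $\zeta=\xi_0-\eta_0$. List all resonant pairs with difference $\zeta$ as $(\xi_j,\eta_j)$, $j\ge0$. Put
$$
f_j=A_{\xi_j}\cdot\overline{A_{\eta_j}},\qquad s_j=\xi_j+\eta_j\neq0,\qquad e_j=\frac{s_j}{2\omega_{\xi_j}(0)}=\frac{s_j}{\big(\omega_\zeta(0)^2+\omega_{s_j}(0)^2\big)^{1/2}} .
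$$
The last equality is the parallelogram law. It shows that the $e_j$ are nonzero and pairwise distinct. Avoiding countably many hyperplanes, we can choose a symmetric matrix $\Xi$ such that the numbers $\Xi^{ab}\zeta_a(e_j)_b$ are nonzero and pairwise distinct.

We define a curve $\mathcal U_0^\delta$ through $\mathcal U_0$ as follows.

- Set $(\gamma_0^\delta)^{-1}=\gamma_0^{-1}+\delta\Xi$, and keep $\kappa_0$ and $v_0$.
- Let $A^\delta_\xi(0)$ be the positive multiple of $P_\xi(\gamma^\delta_0)A_\xi(0)$ for which $n_\xi$ is unchanged. These amplitudes determine $h_0^\delta$ and $q_0^\delta$.
- Add to $\rho_0$ the constant required by the first condition in (1.9).

The condition $\sum n_\xi\xi=0$ is preserved. So for small $|\delta|$ the curve satisfies the hypotheses of Lemma 5.1.

All the backgrounds $\gamma^\delta(t)$ solve the same analytic system (1.11), with data analytic in $\delta$. Hence
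$$
\psi_j(t)=\partial_\delta\big[\omega_{\xi_j}(\gamma^\delta(t))-\omega_{\eta_j}(\gamma^\delta(t))\big]_{\delta=0}
$$
is analytic in $t$, and $\psi_j(0)=\Xi^{ab}\zeta_a(e_j)_b$. In particular, each $\psi_j$, and each $\psi_j-\psi_0$ with $j\ne0$, is nonzero almost everywhere.

For $\alpha\in\mathbb N$, take the data of Lemma 5.1 with $\delta=\alpha\epsilon$. This family converges to $\mathcal U_0$ with $d_\epsilon=O(\epsilon)$. Once $\epsilon$ is small depending on $\alpha$, its initial bound $M_0$ is independent of $\alpha$. So is the existence time $T_0$. Fix $T\le T_0$.

Apply (4.9), comparing with the averaged solution that starts from $\mathcal U_0^{\alpha\epsilon}$. We get $\|\gamma^\epsilon-\gamma^{\delta}|_{\delta=\alpha\epsilon}\|\le C\epsilon$ on $[0,T]$, with $C$ independent of $\alpha$. Since $\omega_{\xi_j}\equiv\omega_{\eta_j}$ at $\delta=0$, Taylor's formula gives
$$
|\dot\chi^\epsilon_{\xi_j\eta_j}-\alpha\psi_j|\le C_j(1+\alpha^2\epsilon),\qquad\chi^\epsilon_{\xi_j\eta_j}(0)=0 .
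$$
For each $\alpha$, choose a sequence $\epsilon\to0$ as in Lemma 4.3 along which each of these phases converges uniformly. The limits $\chi_j^\alpha$ satisfy $|\dot\chi^\alpha_j-\alpha\psi_j|\le C_j$. By (4.10), the resulting source has Fourier coefficient
$$
\widehat{D^\alpha_{\rm res}}(t,\zeta)=\tfrac12\sum_jf_j(t)e^{i\chi^\alpha_j(t)},\qquad\sum_j\|f_j\|_{L^\infty(0,T)}<\infty. \tag{5.1}
$$

We claim that this function on $[0,T]$ depends on $\alpha$. Suppose it does not. Letting $\alpha\to\infty$ and using Lemma 2.5, we find that it is zero. Now multiply (5.1) by $e^{-i\chi_0^\alpha}$ and let $\alpha\to\infty$ again. All terms with $j\ne0$ tend weakly to zero, so $f_0=0$ on $[0,T]$. This is impossible, since $f_0$ is analytic and not identically zero.

Thus two values of $\alpha$ give different sources on the same limiting background. The momentum equation in (1.13) determines $\partial\Phi$ from $(\rho,v)$, and the Poisson equation then determines the source. So the two fluid limits differ. Thin the two sequences of $\epsilon$ so that they are disjoint. Use the second family on its sequence and the first family for all other $\epsilon$. The resulting family has $d_\epsilon=O(\epsilon)$ and no fluid limit. ∎

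## Appendix. The scaled equations

Let $G$ be Newton's constant and $c$ the speed of light. Choose a reference density $\rho_*$ and a reference length $l_*$, and set
$$
t_*=(8\pi G\rho_*)^{-1/2},\qquad\epsilon=\frac{l_*}{ct_*}.
$$
Measure time, length, density and pressure in the units $t_*$, $l_*$, $\rho_*$ and $\rho_*l_*^2/t_*^2$. Dividing the physical metric by $(ct_*)^2$ gives (1.1) and (1.2).

Equation (1.1) is equivalent to
$$
\mathrm{Ric}(\mathbf g)=\mu\,u\otimes u+\big(\tfrac12(\rho-\epsilon^2p)+\Lambda\big)\mathbf g .
$$
The spatial components of this tensor are $\epsilon^2\Sigma$, and its normal component is $f-|k|_g^2$. The standard $3+1$ identities [CB3, Chapter VI], applied to the spatial metric $\epsilon^2g$, give (1.4), (3.1) and
$$
\begin{aligned}
(\partial_t-\mathcal L_\beta)k&=\epsilon^{-2}\big(\nabla^2N-N\,\mathrm{Ric}(g)\big)+N(2kg^{-1}k-\tau k+\Sigma),\\
(\partial_t-\beta^a\partial_a)\tau&=\epsilon^{-2}\Delta_gN-Nf .
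\end{aligned}
$$
With (1.3) and (2.2), these are (3.2) and (3.3).

For the shift, put $\mathfrak g^{ij}=\sqrt{\det g}\,g^{ij}$. The harmonic condition is $\partial_j\mathfrak g^{ij}=0$. It implies $\partial_j(\mathcal L_\beta\mathfrak g)^{ij}=-\mathfrak g^{ab}\partial_a\partial_b\beta^i$. By (3.1),
$$
(\partial_t-\mathcal L_\beta)\mathfrak g^{ij}=\sqrt{\det g}\,N(\tau g^{ij}-2k^{ij}).
$$
Applying $\partial_j$ and using the momentum constraint gives (3.4).

The Bianchi identity gives the Euler equations
$$
u(\rho)+\mu\operatorname{div}_{\mathbf g}u=0,\qquad\mu(\nabla_uu)_j+\epsilon^2p'\big(\partial_j\rho+\epsilon^2v_j\,u(\rho)\big)=0 .
$$
Using (1.2), (3.1) and the harmonic condition, we compute
$$
\begin{aligned}
\operatorname{div}_{\mathbf g}u&=\mathbf n(W)+W\tau+N^{-1}\operatorname{div}_g(Nv)=\mathcal D^iv_i-F_0,\\
(\nabla_uu)_j&=u(u_j)-\tfrac12u^\alpha u^{\alpha'}\partial_j\mathbf g_{\alpha\alpha'}=\epsilon^2\big(u(v_j)-F_j\big).
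\end{aligned}
$$
Since $G^{ij}(\partial_j+\epsilon^2v_j\,u)=\mathcal D^i$, these identities yield (3.5).
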